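# L-space homology spheres with lens space surgeries: the conjectures of Rasmussen and Tange

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove J. Rasmussen's conjecture that every simple knot in a lens space with an L-space homology sphere surgery is one of the knots found by Berge and Tange. The proof is elementary and uses no computer calculation. We then prove Tange's conjecture that an L-space homology sphere with a positive lens space surgery, on any knot, has correction term 0 or 2. We also obtain Baker's conjectured classification of doubly primitive knots in the Poincaré sphere, and a new proof of Greene's lens space realization theorem.

## 1. Introduction

All surgeries in this paper are integral, and lens spaces have finite fundamental group. Let $\Sigma$ be the Poincaré sphere, oriented as the boundary of the negative $E_8$ plumbing, so that $d(\Sigma)=2$. The only known irreducible L-space homology spheres are $S^3$ and $\pm\Sigma$.

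Let $K(p,q,k)\subset L(p,q)$ be the simple knot in the homology class $k$, as in [R]. It has a homology sphere surgery exactly when $q\equiv\pm k^2\pmod p$. That homology sphere is an L-space exactly when the genus of the knot is less than $(p+1)/2$ [R, Lemma 2.6, Theorem 4.3, Proposition 4.5].

Berge [Be] showed that the surgery is $S^3$ for the following pairs $(p,k)$. We use the form of the list in [R, §6.2], allowing $k$ to have either sign.

- **I, II:** $p\equiv ik\pm1 \pmod{k^2}$, with $\gcd(i,k)\le 2$.
- **III:** $p\equiv\pm(2k+1)d\pmod{k^2}$, with $d\mid k-1$ and $(k-1)/d$ odd.
- **IV:** $p\equiv\pm(k-1)d\pmod{k^2}$, with $d\mid 2k+1$.
- **V:** $p\equiv\pm(k+1)d\pmod{k^2}$, with $d\mid k+1$ and $d$ odd.
- **VII, VIII:** $k^2+k\pm1\equiv0\pmod p$.
- **IX, X:** $(22\nu^2+9\nu+1,\,11\nu+2)$ and $(22\nu^2+13\nu+2,\,11\nu+3)$, with $\nu\in\mathbb Z$.

Tange [T1, T2] showed that the surgery is the Poincaré sphere for the following pairs, where $\nu\neq0$.

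| | $p$ | $k$ | | $p$ | $k$ |
|---|---|---|---|---|---|
| A₁ | $14\nu^2+7\nu+1$ | $7\nu+2$ | F₂ | $69\nu^2+29\nu+3$ | $23\nu+5$ |
| A₂ | $20\nu^2+15\nu+3$ | $5\nu+2$ | G₁ | $85\nu^2+19\nu+1$ | $17\nu+2$ |
| B | $30\nu^2+9\nu+1$ | $6\nu+1$ | G₂ | $85\nu^2+49\nu+7$ | $17\nu+5$ |
| C₁ | $42\nu^2+23\nu+3$ | $7\nu+2$ | H₁ | $99\nu^2+35\nu+3$ | $11\nu+2$ |
| C₂ | $42\nu^2+47\nu+13$ | $7\nu+4$ | H₂ | $99\nu^2+53\nu+7$ | $11\nu+3$ |
| D₁ | $52\nu^2+15\nu+1$ | $13\nu+2$ | I₁ | $120\nu^2+16\nu+1$ | $12\nu+1$ |
| D₂ | $52\nu^2+63\nu+19$ | $13\nu+8$ | I₂ | $120\nu^2+20\nu+1$ | $20\nu+2$ |
| E₁ | $54\nu^2+15\nu+1$ | $27\nu+4$ | I₃ | $120\nu^2+36\nu+3$ | $12\nu+2$ |
| E₂ | $54\nu^2+39\nu+7$ | $27\nu+10$ | J | $120\nu^2+104\nu+22$ | $12\nu+5$ |
| F₁ | $69\nu^2+17\nu+1$ | $23\nu+3$ | K | $191$ | $15$ |

We call $K(p,\pm k^2,k)$, and also its surgery dual, a *Berge knot* or a *Tange knot* if $(p,\tilde k)$ is on the corresponding list for some $\tilde k\equiv\pm k^{\pm1}\pmod p$.

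**Theorem A** (Conjecture 1 of [R]). *Every simple knot in $L(p,q)$ with a homology sphere surgery and with genus less than $(p+1)/2$ is a Berge knot or a Tange knot.*

The next theorem concerns arbitrary knots.

**Theorem B.** *Let $Y$ be an L-space homology sphere. Suppose that $p$-surgery on a knot $J\subset Y$ is a lens space $Z$, where $p>0$. Then one of the following holds.*

1. *$d(Y)=0$ and $p\ge2g(J)$. The dual of $J$ is homologous in $Z$ to a Berge knot whose dual has the same Alexander polynomial as $J$.*
2. *$d(Y)=2$ and $p\ge2g(J)$. The same statement holds with a Tange knot.*
3. *$d(Y)=2$ and $p=2g(J)-1$. The dual of $J$ is homologous in $Z$ to a Berge knot.*

*In particular $d(Y)\in\{0,2\}$, which proves [T1, Conjecture 1.1].*

**Corollary C.** *An L-space homology sphere obtained by surgery on a one-bridge knot in a lens space is $S^3$ or $\pm\Sigma$. Every doubly primitive knot in $\Sigma$ is dual to a Tange knot or to one of Hedden's knots $T_L,T_R$, which proves [Ba, Conjecture 6].*

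**Previous results.** J. Rasmussen checked Theorem A by computer for $p\le10^5$ [R], and S. D. Rasmussen proved it for $p>k^2$ [SR]. Greene [Gr1] solved the lens space realization problem, which is the case $Y=S^3$ of Theorem B. For $Y=\Sigma$ and $p\geq 2g(J)$, Caudell [C] determined the lens spaces and Alexander polynomials with computer assistance. He also showed that for $Y=\Sigma$ and $p=2g(J)-1$ the lens space arises from a Berge knot. Tange [T3] excluded $Y=-\Sigma$. Greene, Liang and Luecke [GLL] recently classified the simple knots with $S^1\times S^2$ surgeries.

The methods of Greene and Caudell start from a known homology sphere, whose definite fillings are controlled by gauge theory. Theorems A and B apply to all L-space homology spheres, known or not. They do not determine the isotopy class of $J$, and we do not prove the Berge conjecture.

**Method.** The genus bound forces the lattice points in a certain rectangle to be almost evenly spaced in both directions (§2). By the three-gap theorem, either their ranks are linear functions of position, or the rectangle contains a specific configuration of five points (§3). The linear case produces the families of Berge and Tange (§§4–5). The other case adds only the sporadic pair $(191,15)$ (§6). Theorem B needs a further obstruction, which comes from tight contact structures (§7).

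## 2. The rectangle

The case $p\le2$ of Theorem A is trivial, so let $p\ge3$. A *triple* $(p;k,l)$ consists of integers $0<k,l<p$ with
$$kl=mp+\varepsilon,\qquad \varepsilon=\pm1 .$$
It represents the knot $K(p,q,k)$ with $q\equiv kl^{-1}$. We call it *admissible* if this knot has genus $g<(p+1)/2$, and *listed* if the knot is a Berge or Tange knot. By [R, Lemma 2.5], both properties are preserved by exchanging $k$ and $l$, and by replacing $l$ with $p-l$. The words "by symmetry" refer to the exchange of $k$ and $l$.

Define $f:\mathbb Z/p\to\mathbb Z$ by $f(0)=0$ and
$$f(y+1)-f(y)=\begin{cases}k-p&\text{if } qy\equiv1,\dots,k \pmod p,\\ k&\text{otherwise.}\end{cases}$$
By [R, Theorem 4.3 and Proposition 6.1], $\max f-\min f=2g-1+p$. Thus admissibility means $\max f-\min f\le2p-1$. This is the only further input to Theorem A.

Put
$$L=\{(x,y)\in\mathbb Z^2: ky\equiv lx \!\!\pmod p\},\qquad R=L\cap\big((0,k)\times(0,l)\big),$$
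$$Q=(k,l),\qquad W=k+l,\qquad n=|R|,\qquad \theta=m+1-n.$$
The lattice $L$ has index $p$ and projects onto $\mathbb Z$ in each coordinate. Distinct points of $R$ have distinct $x$-coordinates and distinct $y$-coordinates. A point $P\in R$ therefore has *ranks* $i,j\in\{1,\dots,n\}$ in the orders of increasing $x$ and increasing $y$.

**Lemma 2.1.** *Let the triple be admissible. For $P=(x,y)\in R$ with ranks $i,j$, the two expressions*
$$\psi(P)=lx-p(i-1)-\frac{\theta p+\varepsilon}{2}=ky-p(j-1)-\frac{\theta p+\varepsilon}{2}\tag{1}$$
*agree. Moreover $\psi(Q-P)=-\psi(P)$, and*
$$|\psi(P)|\le (W-1)/2.\tag{2}$$
*If $k<p/2$, then $\psi$ is injective and*
$$|\psi(P)+\psi(P')|\le W-3\qquad\text{for }P\neq P'.\tag{3}$$

*Proof.* Let $y_1\equiv q^{-1}$ and $D(y)=f(y+y_1)-f(y)$. The difference $D(y+1)-D(y)$ is $-p$ at $y\equiv0$, is $p$ at $y\equiv l$, and vanishes elsewhere. Since $\sum_y D(y)=0$, we get $D(y)=l-p$ for $1\le y\le l$, and $D(y)=l$ for the other residues.

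Compute $f(y)$ first by $y$ steps of size $1$, and then by $x$ steps of size $y_1$. This gives
$$f(y)=ky-p(j-1)=lx-p(i-1).$$
The map $P\mapsto Q-P$ reverses both orders, and $\theta p+\varepsilon=kl-(n-1)p$. Hence this map negates $\psi$.

For each point of $R$, both $f(y)$ and $f(y+1+y_1)=f(y)-2p+W$ are values of $f$. Admissibility therefore gives $\max\psi-\min\psi\le W-1$, which is (2).

Finally, $\psi(P)-\psi(P')$ is an integer congruent to $l(x-x')$ modulo $p$. If it were $0$ or $\pm1$, then $x-x'\equiv0$ or $\pm k$. This is impossible when $0<|x-x'|<k<p/2$. So distinct points have values differing by at least $2$, and (3) follows from (2). ∎

Call an admissible triple *reduced* if $k\ne l$, $k,l<p/2$ and $m\ge2$. Its *complement* is $(p;k,p-l)$, whose data we mark with a star.

**Lemma 2.2.** *It suffices to prove that reduced triples are listed. A reduced triple satisfies*
$$\theta\in\{1,2\},\qquad\theta^*=3-\theta,\qquad k,l\ge2m+1 .$$

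*Proof.* We may assume $k\le l\le p/2$.

Suppose $k=l$. The case $k=1$ is of type I. For $k\ge 2$, the set $R$ consists of $k-1$ diagonal points, and (2) gives $(k-2)(p-k)\le2k-1$. So $(p,k)$ is $(5,2)$, of type II, or $(8,3)$, which is A₁ with $\nu=-1$.

Suppose $k<l$. If $R$ is nonempty, (2) at its leftmost point gives $2l-\theta p-\varepsilon\le W-1$, so $\theta\ge1$. This also holds if $R$ is empty. In the same way $\theta^*\ge1$. The $x$-coordinates of $R$ and of $R^*$ partition $\{1,\dots,k-1\}$, and $m^*=k-m$. Hence $\theta+\theta^*=3$.

If $m=1$, then $\gcd(k,l)-1\le n\le1$, so $p=kl-\varepsilon$ is of type I or II. If $m\ge2$, then $k\ge3$ and $2mp\le k(p-1)+2<kp$. ∎

## 3. A dichotomy

In this section the triple is admissible and $R\neq\emptyset$. Define four vectors of $L$ as follows.

- $u=(\alpha,\gamma)$ is the leftmost point of $R$.
- $u'=(\gamma',\alpha')$ is the lowest point of $R$.
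- $v=(\beta,-\delta)$ has the least $\beta>0$ subject to $0<\delta<l$.
- $v'=(-\delta',\beta')$ has the least $\beta'>0$ subject to $0<\delta'<k$.

Symmetry exchanges primed and unprimed objects.

An *$x$-step* is the vector from a point of $R$ to the next point in the $x$-order, and *$y$-steps* are defined likewise. By (1), an $x$-step $w$ changes $\psi$ by $l\,x(w)-p$, and a $y$-step $w$ changes it by $k\,y(w)-p$. Also
$$\psi(u)=l\alpha-\frac{\theta p+\varepsilon}{2},\qquad\psi(u')=k\alpha'-\frac{\theta p+\varepsilon}{2}.\tag{4}$$

The next lemma is a form of the three-gap theorem [Sl].

**Lemma 3.1.**

(a) *The vectors $u,v$ form a basis of $L$, so $\gcd(\alpha,\beta)=1$. If $l<p/2$, then $\alpha\ne\beta$.*

(b) *Two points of $R$ differing by $u$ or by $v$ are consecutive in the $x$-order.*

(c) *Every $x$-step other than $u,v$ equals $u+v$. It starts at a point $P$ with $l-\gamma<y(P)<\delta$.*

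*Proof.* We first make an observation. Suppose $w\in L\setminus\{u,v\}$ has $x(w)>0$, $y(w)\ne0$ and $-\delta\le y(w)\le\gamma$. Then $x(w)\ge\alpha+\beta$. Indeed, if $y(w)>0$, then $x(w)>\alpha$ and $-l<y(w-u)\le0$, so $x(w-u)\ge\beta$. The case $y(w)<0$ is similar.

(a) By the observation, and because $\alpha,\beta<p$, the triangle with vertices $0,u,v$ contains no other point of $L$. If $\alpha=\beta$, then $p$ divides $\gamma+\delta<2l$.

(b) Suppose $P+w\in R$ lies between $P$ and $P+u$. Minimality of $\alpha$ gives $y(w)<0$. Then $u-w$ contradicts that minimality. The argument for $v$ is the same.

(c) No point of $L$ with $0<x<k$ has $y=0$ or $y=l$. Let $w\ne u,v$ be the step from $P$. If $y(w)>0$, then $P+u\notin R$ and $x(w)>\alpha$, so $y(P)+\gamma>l$ and $y(w)<\gamma$. Similarly, $y(w)<0$ implies $y(w)>-\delta$. Hence $x(w)\ge\alpha+\beta$. Since neither $P+u$ nor $P+v$ lies in $R$, we get $l-\gamma<y(P)<\delta$. Then $P+u+v\in R$, so $w=u+v$. ∎

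Call $R$ *nonlinear* if $u+v$ is an $x$-step and $u'+v'$ is a $y$-step. Otherwise call it *linear*.

**Lemma 3.2.** *Let $R$ be linear and put $N=n+1$. The rank map $P\mapsto(i,j)$ extends to an isomorphism*
$$\varphi:L\to M=\{(i,j)\in\mathbb Z^2:j\equiv\mu i\!\!\pmod N\}.$$
*It satisfies $\varphi(R)=M\cap(0,N)^2$, $\varphi(Q)=(N,N)$, $\varphi(u)=(1,\mu)$ and $\varphi(u')=(\mu',1)$, where $\mu\mu'\equiv1 \pmod N$. There are integers $e,e'$ such that*
$$k=N\alpha+(\mu-1)e,\qquad l=N\alpha'+(\mu'-1)e',\qquad le+ke'=Np-kl,\tag{5}$$
$$\psi=\frac{le+ke'}2-\frac{ke'i+lej}{N}\quad\text{on }R.\tag{6}$$
*Moreover $\gcd(\alpha,e)=\gcd(\alpha',e')=1$.*

*Proof.* By symmetry, assume that every $x$-step is $u$ or $v$. The homomorphism $i:L\to\mathbb Z$ with $i(u)=i(v)=1$ is then the $x$-rank on $R$. By (1), the homomorphism $j=i+(ky-lx)/p$ is the $y$-rank.

Writing $Q=u+(Q-u)$ gives $\varphi(Q)=(N,N)$. Thus $\det(\varphi Q,\varphi P)=(N/p)\det(Q,P)$, and $\varphi(L)$ has index $N$. It contains $\varphi(u)=(1,\mu)$, so it equals $M$. The description of $\varphi(R)$ follows by counting.

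Write $\varphi^{-1}(0,N)=(-e,\,l+e')$. Then
$$Nx=(k+e)i-ej,\qquad Ny=-e'i+(l+e')j .$$
Together with $ky-lx=p(j-i)$ and (1), these give (5) and (6). Finally, $\alpha$ and $-e$ are the $x$-coordinates of a basis of $L$, so they are coprime. The same holds for $\alpha'$ and $e'$. ∎

**Lemma 3.3.** *Let $R$ be nonlinear. Then $R$ contains*
$$U=-v-v',\qquad S=u'-v,\qquad S'=u-v'.$$
*The $x$-step from $U$ is $u+v$ and ends at $S'$. The $y$-step from $U$ is $u'+v'$ and ends at $S$. We have $U\ne u,u'$, $S\ne u$ and $S'\ne u'$, and*
$$\begin{gathered}\psi(S)=\psi(u')-l\beta+p,\qquad \psi(S')=\psi(u)-k\beta'+p,\\ \psi(U)=2p-l\beta-k\beta'-\frac{\theta p+\varepsilon}2 .\end{gathered}\tag{7}$$

*Proof.* Let $u+v$ be the $x$-step from $P$. Comparing $v'$ with $-(P+v)$ gives $\beta'\le\delta-y(P)$. Hence $l-\gamma<y(P)\le y(U)<\delta$. By symmetry $k-\gamma'<x(U)<\delta'$. So $U\in R$, while $U+u$ and $U+v$ are not in $R$.

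The vector $U+u-Q$ has $0<y<l$ and $x<\alpha$, so it has $x<0$. Then $U+u+v-Q$ has $-l<y<0$ and $x<\beta$, so it too has $x<0$. Thus $S'=U+u+v$ lies in $R$ and is the $x$-successor of $U$. The claim about $S$ is symmetric. Now (7) follows from Lemma 3.1(b).

Since $Q-u\in R$, we have $y(U)>l-\gamma\ge\alpha'$, so $U\neq u'$. If $S=u$, then $S'-U=u'$ would be the $y$-step from $U$, which is false. The other two inequalities follow by symmetry. ∎

## 4. The linear case with θ = 2

The next proposition does not assume that the triple is reduced. We will also apply it to complements.

**Proposition 4.1.** *An admissible triple with $k\ne l$, $m\ge2$, $\theta=2$ and $R$ linear is listed.*

*Proof.* Assume $k<l$. Here $N=m<k$ and $le+ke'=-\varepsilon$. So $e$ and $e'$ are nonzero and have opposite signs, and $b=|e|$, $c=|e'|$ are coprime with $b\le c$.

**Congruences.** Since $k$ is a unit modulo $N$, (5) shows that $\mu-1$ is a unit. As $\mu$ is also a unit, $N$ is odd. Choose $2\le\lambda\le N-1$ with $\lambda(1-\mu)\equiv1\pmod N$. Then (5) gives $k\equiv-e/\lambda$ and $l\equiv e'/(\lambda-1)$. Put $(\tilde k,\tilde l)=\operatorname{sign}(e)\,(k,l)$. We obtain
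$$c\tilde k-b\tilde l=\varepsilon,\qquad \tilde k\equiv-b/\lambda \pmod N,\qquad bc\equiv\varepsilon\lambda(\lambda-1)\pmod N.\tag{8}$$

**An inequality.** Let $\tau$ be the least value of $i+j$ over vectors $(i,-j)\in M$ with $i,j>0$. The vector $(1,\mu-N)$ shows that $\tau<N$. For a minimizing vector, $(i,N-j)$ lies in $\varphi(R)$. At that point (6) reads
$$2N\psi=(ke'-le)(N-\tau)+\varepsilon(i-j).$$
Since $|i-j|\le\tau-2$, (2) gives $(lb+kc+1)(N-\tau)<NW$. Each of $lb$ and $kc$ is at most $(lb+kc+1)/2$. With $z=N-2\tau$, we conclude that
$$1+\frac zN<\frac1b+\frac1c .\tag{9}$$

**Farey parameters.** The elements of $M$ are the vectors $(\lambda t-aN,\,(\lambda-1)t-aN)$ with $a,t\in\mathbb Z$. So $\tau$ is the least denominator of a fraction in the open interval $\big(\frac{\lambda-1}N,\frac\lambda N\big)$.

Let $a_1/t_1<a_2/t_2$ be the Farey parents of that fraction, so that $t_1+t_2=\tau$ and $a_2t_1-a_1t_2=1$. They lie outside the closed interval, whose endpoints have exact denominator $N$.

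Replacing $\lambda$ by $N+1-\lambda$ reflects the interval and preserves $\lambda(\lambda-1)$ modulo $N$. We may therefore assume $t_1\le t_2$, provided we allow both values of $\lambda$ when computing $\tilde k$. Put $r=\lambda t_1-a_1N$ and $s=a_2N-\lambda t_2$. Then
$$\begin{gathered}t_1<r,\qquad 0<s<r,\qquad r-s<t_1+t_2,\qquad N=rt_2+st_1,\\ z=(r-2)t_2+(s-2)t_1,\qquad N\mid bc\,t_1^2-\varepsilon r(r-t_1).\end{gathered}\tag{10}$$
If $r=2$, then $t_1=s=1$, $\lambda=2$ and $z=-1$. If $r\ge3$, then $z\geq t_2-t_1\ge0$, and so $z\ge1$ because $z$ is odd.

**The case $b\ge2$.** By (9), $z<0$. So $r=2$, $bc\equiv2\varepsilon\pmod N$ and $\frac1b+\frac1c+\frac1N>1$. The numbers $b,c,N$ are pairwise coprime, so they are $2,3,5$ in some order. The congruence leaves only $(b,c,N,\varepsilon)=(2,5,3,-1)$. By (8), $(\tilde k,\tilde l)=-(6\nu+1,\,15\nu+2)$, which is family B.

From now on $b=1$. Then (8) and (9) become
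$$Np=c\tilde k^2-\varepsilon\tilde k-\varepsilon,\qquad \tilde k\equiv-1/\lambda\pmod N,\qquad cz<N.\tag{11}$$
If $c=1$, the triple is of type VII or VIII.

**The case $r=2$.** Here $N$ divides $\tilde k-1$ or $2\tilde k+1$, and
$$Np\equiv\varepsilon(\tilde k-1)(2\tilde k+1)\pmod{k^2}.$$
Dividing by the odd number $N$ gives type III or type IV, respectively.

**The case $r\ge3$, $c\ge2$.** The inequality $2z<N$ says that
$$(r-4)t_2<(4-s)t_1,\tag{12}$$
so $r\le6$. We go through the possibilities using (10) and $cz<N$.

- *$r=3$, $t_1=1$.* Here $N\mid c-6\varepsilon$ and $z\ge(N-4)/3$. If $N\ge11$, then $c\le4$, which is impossible. So $(N,c,\varepsilon)$ is $(5,4,-1)$ or $(7,6,1)$.

- *$r=3$, $t_1=2$.* Here $t_2\ge3$, $N\mid4c-3\varepsilon$ and $z\ge(N-8)/3$. If $N\ge23$, then $c\le4$, which is impossible. For $N=11,13,17,19$ we have $z=1,3,3,5$. The solutions are $(11,2,-1)$, $(11,9,1)$, $(13,4,1)$ and $(17,5,1)$.

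- *$r=4$.* Both $s$ and $t_1$ are odd. If $t_1=1$, then $t_2+s\ge4$, so $N\geq 7$, $3z>N$ and $c=2$. As $N\mid2-12\varepsilon$, we get $(7,2,-1)$. If $t_1=3$, then $t_2\ge4$, so $N\ge19$, $4z>N$ and $c\le3$. As $N\mid9c-4\varepsilon$, we get $c=3$ and $N\in\{23,31\}$. For $N=31$ we have $z=11$, which violates $cz<N$. This leaves $(23,3,1)$.

- *$r=5$ or $6$.* Here $N\ge3\tau$, so $c=2$. If $t_1=1$, then $t_2+s\ge5$, contrary to (12). So $t_2>t_1\ge2$, and (12) gives $s\le2$.

  Let $r=5$, so that $N\ge6t_1+5$. For $t_1=2,3,4$, the number $N$ divides a member of $\{7,23\}$, $\{8,28\}$, $\{27,37\}$ respectively. Thus $(t_1,N)=(2,23)$ or $(4,37)$. These require $s=4$ and $s=3$, a contradiction.

  Let $r=6$. Then $s=1$, $t_1$ is odd and $t_2<3t_1/2$. So $(t_1,t_2,N)$ is $(3,4,27)$, $(5,6,41)$ or $(5,7,47)$. Only the first satisfies the divisibility in (10), and it gives $(27,2,1)$.

In each case the congruences $\lambda t_1\equiv r$ and $\lambda t_2\equiv-s$ determine $\lambda$. Substitution in (11) then identifies the family.

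| $N$ | $c$ | $\varepsilon$ | $\lambda$ | $\tilde k \bmod N$ | family |
|---|---|---|---|---|---|
| 5 | 4 | −1 | 3 | −2 | A₂ |
| 7 | 2 | −1 | 4 | −2 | A₁ |
| 7 | 6 | 1 | 3, 5 | 2, 4 | C₁, C₂ |
| 11 | 2 | −1 | 5, 7 | 2, 3 | IX, X |
| 11 | 9 | 1 | 5, 7 | 2, 3 | H₁, H₂ |
| 13 | 4 | 1 | 6, 8 | 2, 8 | D₁, D₂ |
| 17 | 5 | 1 | 8, 10 | 2, 5 | G₁, G₂ |
| 23 | 3 | 1 | 15, 9 | 3, 5 | F₁, F₂ |
| 27 | 2 | 1 | 20, 8 | 4, 10 | E₁, E₂ |

Throughout, $\nu\neq0$ because $k>N$. ∎

## 5. The linear case with θ = 1

**Proposition 5.1.** *A reduced triple with $\theta=1$ and $R$ linear is listed.*

*Proof.* Now $n=m$ and $N=m+1$. We have $k,l\ge2N-1$ and $le+ke'=p-\varepsilon$.

**Case 1: $\mu=1$.** Then $R=\{u,2u,\dots,mu\}$ and $(k,l)=N(\alpha,\alpha')$, with $\alpha,\alpha'\ge2$. Every integer point on the line $ky=lx$ lies in $L$, so $\gcd(\alpha,\alpha')=1$. Also $\alpha\alpha'\equiv\varepsilon\pmod m$.

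Each step changes $\psi$ by $l\alpha-p=-(N\alpha\alpha'-\varepsilon)/m$. So (2) gives
$$(m-1)(N\alpha\alpha'-\varepsilon)<mN(\alpha+\alpha').$$
By integrality $(m-1)\alpha\alpha'\le m(\alpha+\alpha')$, that is, $\frac1\alpha+\frac1{\alpha'}+\frac1m\ge1$. Hence $\{\alpha,\alpha',m\}=\{2,3,5\}$. Up to symmetry the triples are
$$(43;12,18),\quad(53;8,20),\quad(67;9,15),\quad(68;9,15).$$
They lie in A₁, A₂, H₁, C₁, with $\nu=-2,-2,-1,1$ respectively.

**Case 2: $\mu=N-1$.** Assume $k<l$. Every $x$-step equals $w=\varphi^{-1}(1,-1)=(d,-d')$, and $ld+kd'=2p$. The numbers $d,d'$ are not both even, since otherwise $w/2\in L$. Put
$$t=ld-p=p-kd',\qquad\kappa=md-k,\qquad\kappa'=l-md'.$$
Then
$$mt=\kappa l+\varepsilon=\kappa'k-\varepsilon,\qquad(m-1)|t|\le W-1.\tag{13}$$
From $Q=2u+(m-1)w$ we get $\kappa\equiv d$ and $\kappa'\equiv d'\pmod2$. With (13), this shows that $\kappa,\kappa',m$ are pairwise coprime. It also shows that $\kappa,\kappa'$ are nonzero with a common sign $\eta$, and that $b=|\kappa|$ is at most $b'=|\kappa'|$.

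If $b=1$, then $d$ is odd and divides $k+\kappa$. By (13),
$$mp=kl-\varepsilon\equiv-\varepsilon(k+\kappa)^2\pmod{k^2}.$$
Thus $p\equiv-\varepsilon d(k+\kappa)\pmod{k^2}$, which is type V.

If $b\ge2$, put $T=m|t|$. Then $lb=T-\eta\varepsilon$ and $kb'=T+\eta\varepsilon$, so
$$\frac{m-1}mT\le W-1<T\Big(\frac1b+\frac1{b'}\Big).$$
Hence $\{b,b',m\}=\{2,3,5\}$. The pair $(\tilde k,\tilde l)=-\eta(k,l)$ satisfies
$$b\tilde l-b'\tilde k=2\varepsilon,\qquad (\tilde k,\tilde l)\equiv (m+1)(b,-b')\pmod{2m}.$$
The solutions are as follows.

| $(b,b',m)$ | $\varepsilon$ | $(\tilde k,\tilde l)$ | family |
|---|---|---|---|
| $(2,3,5)$ | −1 | $(20\nu+2,\,30\nu+2)$ | I₂ |
| $(2,5,3)$ | −1 | $(12\nu+2,\,30\nu+4)$ | I₃ |
| $(3,5,2)$ | −1 | $(12\nu+1,\,20\nu+1)$ | I₁ |
| $(3,5,2)$ | 1 | $(12\nu+5,\,20\nu+9)$ | J |

Since $k\ge5$, the value $\nu=0$ occurs only for $(22;5,9)$. This triple lies in A₁ with $\nu=1$.

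**Case 3: $2\le\mu\le N-2$.** Then $N\ge5$, $2\le\mu'\le N-2$ and $k,l\ge9$. The point $u+u'=\varphi^{-1}(\mu'+1,\mu+1)$ lies in $R$. The steps to it from $u'$ and from $u$ give
$$p-l\alpha=l(e-\alpha)+ke'+\varepsilon\le W-1,\qquad p-k\alpha'\le W-1.\tag{14}$$

We first show that $e,e'\ge1$. If $e=0$, then $\alpha=1$ and $k=N$, which is too small.

Suppose $e<0$, and let $P$ be the $x$-predecessor of $u'$. The step from $P$ is $\varphi^{-1}(1,\mu-N)$, whose $x$-coordinate is $\alpha+e$. So
$$\psi(u)+\psi(P)=k\alpha'-le-\varepsilon\ge W-1 .$$
By (2) and (3), we have $P=u$, $\alpha'=1$, $e=-1$ and $\varepsilon=1$. Thus $\mu'=2$ and $l=N+e'$, which gives $2e'\ge l-1$. By (14), $ke'=p+l-1<2W$. Together these give $(k-4)(l-5)<20$, contrary to $k,l\ge9$. So $e\ge1$, and $e'\ge1$ by symmetry.

If $e=\alpha$, then both equal $1$, and $k=N+\mu-1$ is too small. Likewise $e'\ne\alpha'$. Since $u\neq u'$, (3) gives
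$$\psi(u)+\psi(u')=l(\alpha-e)+k(\alpha'-e')-2\varepsilon\le W-3 .$$
Hence $e>\alpha$ or $e'>\alpha'$, and by symmetry we assume $e>\alpha$.

Now (14) forces $e=\alpha+1$, $e'=1$, $\varepsilon=-1$ and $\psi(u')=-\psi(u+u')=(W-1)/2$. Injectivity of $\psi$ gives $u+u'=Q-u'$. So $m\ge4$ is even, $\mu=m-1$ and $\mu'=m/2$. By (5),
$$k=(2m-1)\alpha+m-2,\qquad l=(m+1)\alpha'+\tfrac m2-1,\qquad p=l(\alpha+1)+k-1.$$
The equation $2\psi(u')=W-1$ becomes $2k(\alpha'-1)=l(\alpha+2)-3$. This simplifies to
$$m(2\alpha\alpha'-3\alpha-2)=2(\alpha'-1)(\alpha+2)-2 .$$

If $\alpha'=1$, or if $\alpha\ge2$ and $\alpha'\ge3$, it forces $m<4$. If $\alpha'=2$, it reads $(m-2)(\alpha-2)=6$. If $\alpha=1$, it reads $(m-3)(2\alpha'-5)=7$. So $(m,\alpha,\alpha')$ is $(4,5,2)$, $(8,3,2)$, $(4,1,6)$ or $(10,1,3)$. The corresponding triples are
$$(102;37,11),\quad(134;51,21),\quad(70;9,31),\quad(100;27,37).$$
They lie in C₂, D₂, E₁, E₂ respectively, each with $\nu=1$. ∎

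## 6. The nonlinear case

**Proposition 6.1.** *A reduced triple with $R$ nonlinear is listed.*

*Proof.* We use the points of Lemma 3.3 and the values (4) and (7). Recall that $\alpha\ne\beta$ and $\alpha'\ne\beta'$. Put
$$w=u+v,\qquad G=\alpha+\beta,\qquad G'=\alpha'+\beta'.$$
The two steps from $U$ give
$$lG<p+W,\qquad kG'<p+W.\tag{15}$$

**Step 1: $\theta=1$.** Suppose that $\theta=2$, and assume $k<l$. By (3),
$$\psi(u)+\psi(U)=l(\alpha-\beta)-k\beta'-\varepsilon\ge-(W-3).$$
So $\alpha>\beta$, and in the same way $\alpha'>\beta'$. Then
$$\psi(S)+\psi(S')=l(\alpha-\beta)+k(\alpha'-\beta')-\varepsilon\ge W-1 .$$
This forces $S=S'$, $\alpha=\beta+1$ and $\varepsilon=1$.

Hence $w=u'+v'=(G,G')$. This vector is a difference of two points of $R$ and has positive coordinates, so $w\in R$. It is the $x$-successor of $u$, so $\psi(w)=lG-2p-\frac12$. Then (2) gives
$$2lG>4p-W.$$
With (15) this yields $2p<3W<6l$, and then $lG<5l$. Since $G=2\beta+1$, we have $G=3$. But then $6l>4p-W>8l-2l$, a contradiction.

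So $\theta=1$. By (3),
$$\psi(u)+\psi(S)=l(\alpha-\beta)+k\alpha'-\varepsilon\le W-3.\tag{16}$$
Hence $\alpha<\beta$, and by symmetry $\alpha'<\beta'$.

**Step 2: $u+u'=Q$.** The highest point of $R$ is $Q-u'$ and the rightmost is $Q-u$. So either $u+u'=Q$ or $u+u'\in R$. Suppose the latter. Then $\psi(u+u')=l\alpha+k\alpha'-(3p+\varepsilon)/2$, and
$$\psi(u+u')+\psi(U)=l(\alpha-\beta)+k(\alpha'-\beta')-\varepsilon\le-(W-1).$$
This forces $U=u+u'$, $\beta=\alpha+1$, $\beta'=\alpha'+1$ and $\varepsilon=-1$. Thus $w=-(u'+v')=(G,-G')$. Equating the two formulas for $\psi(U)$ gives $lG+kG'=3p$.

The *level* $(G'x+Gy)/p=\det(w,(x,y))/p$ is an integer on $L$, and it equals $3$ at $Q$. So every point of $R$ has level $1$ or $2$. Since $u+u'\in R$, the point $u'$ has level $1$. As $u'$ is lowest, every point of $R$ to its right has level $2$.

Consequently every $x$-step from $U$ onward is parallel to $w$, and so equals $w$. Each such step changes $\psi$ by $lG-p=2p-kG'$, which is positive by (15). Therefore $\psi(S')\le\psi(Q-u)=-\psi(u)$. By symmetry $\psi(S)\le-\psi(u')$. However, (16) and its symmetric version give
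$$\psi(u)+\psi(S)+\psi(u')+\psi(S')=l(\alpha-1)+k(\alpha'-1)+2>0 .$$
This is a contradiction.

So $u+u'=Q$, and $\psi(u)+\psi(u')=0$ gives
$$l\alpha+k\alpha'=p+\varepsilon.\tag{17}$$

**Step 3: the case $\alpha=1$ or $\alpha'=1$.** By symmetry let $\alpha=1$. Since $\gamma=l-\alpha'$, the vector $u$ is not an $x$-step. Since $\beta\ge2$, no two points of $R$ have adjacent $x$-coordinates.

The $x$-coordinates of $R^*$ are the remaining elements of $\{1,\dots,k-1\}$. So $\alpha^*\ge2$, and every $x$-step of $R^*$ has $x$-coordinate at most $2$. Hence $u^*+v^*$ is not an $x$-step, and $R^*$ is linear. Also $\theta^*=2$ and $m^*=k-m\ge2$. By Proposition 4.1, the triple is listed.

**Step 4: the case $\alpha,\alpha'\ge2$.** By (17) and (3),
$$-\psi(u)-\psi(U)=l(\beta-2\alpha)+k(\beta'-\alpha')+2\varepsilon\le W-3.$$
So $\beta\le2\alpha$, and coprimality gives $\beta<2\alpha$. By symmetry $\beta'<2\alpha'$. Then
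$$\psi(S)+\psi(S')=l(2\alpha-\beta)+k(2\alpha'-\beta')-2\varepsilon\ge W-2 .$$
This forces $S=S'$, $G=3\alpha-1$, $G'=3\alpha'-1$ and $\varepsilon=1$.

Now $w=(G,G')$ is both the $x$-step and the $y$-step from $U$, so $lG=kG'$. As $w$ is primitive in $L$, we have $Q=Nw$ for an integer $N$.

Put $E=\alpha G'+\alpha'G$. By (17), $p=NE-1$. Since $u=(\alpha,l-\alpha')$, we also have $p=\det(w,u)=NGG'-E$. Solving for $N$ gives
$$N=2+\frac{3(\alpha+\alpha'-1)}{3\alpha\alpha'-2\alpha-2\alpha'+1}.$$
Since $k\neq l$, we may assume $\alpha<\alpha'$. For $\alpha\ge3$ the fraction lies strictly between $0$ and $1$. For $\alpha=2$ it equals $(3\alpha'+3)/(4\alpha'-3)$, which is an integer only for $\alpha'=6$. The triple is then $(191;15,51)$, which is Tange's knot K. ∎

Lemma 2.2 and Propositions 4.1, 5.1 and 6.1 prove Theorem A.

## 7. Arbitrary knots

### 7.1. A consequence of tightness

Let $Z\ne S^3$ be a lens space. Let $X$ and $X^*$ be the negative definite linear plumbings, with all weights at most $-2$, bounded by $Z$ and $-Z$. Let $A$ and $A^*$ be their intersection lattices with the sign reversed.

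Spin$^c$ structures on $Z$ correspond to characteristic covectors of $A$ modulo $2A$. By [OS2], a shortest representative $\xi$ of $\mathfrak s$ satisfies
$$4d(Z,\mathfrak s)=\operatorname{rk}A-|\xi|^2.\tag{18}$$
The same holds for $A^*$ and $-Z$.

**Lemma 7.1.** *If $\mathfrak s$ is the spin$^c$ structure of a tight contact structure on $-Z$, then the shortest representatives of $\mathfrak s$ affinely span $A\otimes\mathbb R$.*

The proof describes a Voronoi cell as the projection of a cube, following ideas in [BHN, Gr2].

*Proof.* Put
$$V(A)=\{\xi\in A\otimes\mathbb R:\ \xi\cdot y\le|y|^2\text{ for all }y\in A\}.$$
A characteristic covector is shortest in its class exactly when it lies in $V(A)$.

*The vertices of $V(A)$ are characteristic.* Let $v_1,\dots,v_n$ be the plumbing basis, with $|v_i|^2=a_i\ge2$ and $v_i\cdot v_{i+1}=-1$. For $y=\sum y_iv_i$, with $y_0=y_{n+1}=0$, we have
$$|y|^2=\sum_{i=1}^n(a_i-2)y_i^2+\sum_{i=0}^n(y_i-y_{i+1})^2.$$
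Decompose $y$ using the components of the sets $\{i:y_i\ge t\}$ and $\{i:y_i\le-t\}$, for $t\ge1$. This writes $y$ as a sum of interval vectors $\pm(v_i+\dots+v_j)$ with pairwise nonnegative products. So the inequalities for interval vectors define $V(A)$.

Write $\xi=\xi_0+2\zeta$ with $\xi_0$ characteristic. In the coordinates $\zeta\cdot v_i$, these inequalities have integer bounds. Their matrix is an interval matrix, hence totally unimodular. This proves the claim.

*The cell $V(A)$ is the projection of a cube.* By Donaldson's theorem [D], the lattice of $X\cup X^*$ is $\mathbb Z^N$, where $N=\operatorname{rk}A+\operatorname{rk}A^*$. Let $\pi$ and $\pi^*$ be the orthogonal projections to $A\otimes\mathbb R$ and $A^*\otimes\mathbb R$, and let $C=[-1,1]^N$. For $\chi\in C$ and $y\in\mathbb Z^N$ we have $\chi\cdot y\le|y|^2$. So $\pi(C)\subset V(A)$.

Conversely, let $\xi\in V(A)$ and $\xi^*\in V(A^*)$ be characteristic covectors representing the same spin$^c$ structure. They glue to a characteristic vector $\chi=\xi+\xi^*$. By (18), $|\chi|^2=N$, so $\chi\in\{\pm1\}^N$. Applying this to the vertices of $V(A)$ gives $\pi(C)=V(A)$. Likewise $\pi^*(C)=V(A^*)$.

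*Tightness.* By Giroux [Gi] and Honda [Ho], every tight contact structure on $-Z$ is obtained by Legendrian surgery on the chain of unknots describing $X^*$. The rotation numbers give a representative $\xi^*$ of $\mathfrak s$ with $|\xi^*\cdot v_i^*|\le a_i^*-2$ [Go]. Thus $\xi^*\cdot y\le|y|^2-2$ for all interval vectors $y$, and $\xi^*$ is interior to $V(A^*)$. It follows that $\xi^*=\pi^*(\chi')$ for some interior point $\chi'$ of $C$.

Let $\xi\in V(A)$ represent $\mathfrak s$, and put $\chi=\xi+\xi^*\in\{\pm1\}^N$. The vector $\chi-\chi'$ lies in $A\otimes\mathbb R$, and its coordinates have the same signs as those of $\chi$. Pairing with this vector is maximized on $C$ only at $\chi$. So it is maximized on $V(A)$ only at $\xi$, and $\xi$ is a vertex.

Hence the vectors $y\in A$ with $\xi\cdot y=|y|^2$ span $A\otimes\mathbb R$. For each of them, $\xi-2y$ is another shortest representative of $\mathfrak s$. ∎

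### 7.2. Proof of Theorem B

Let $K\subset Z$ be dual to $J$, and let $K'$ be the simple knot homologous to $K$. Then $K'$ is dual to a knot $J'$ in a homology sphere $Y'$ with $Y'_p(J')=Z$. We use the following results of Rasmussen [R, Theorems 1 and 2, Propositions 3.1, 4.5 and 5.4]. In his notation $Y=K_{-1}$.

- We have $p\ge2g(J)-1$ and $p\ge2g(J')$, and $Y'$ is an L-space.
- If $p\ge2g(J)$, then $\Delta_J=\Delta_{J'}$.
- If $p=2g(J)-1$, then $d(Y)=d(Y')+2$. The knot Floer homology of $K$ has rank $3$ in one spin$^c$ structure $\mathfrak s_0$, and rank $1$ in the others. The generator of lowest Alexander grading lies in $\mathfrak s_0$ and survives to $\widehat{HF}(Z)$.

We also use the surgery formula of [OS1, §7], as stated for L-space homology spheres in [T1, §2]:
$$d(Y_p(J),i)=d(Y)+\frac{(p-2|i|)^2-p}{4p}-2t_i(J),\qquad|i|\le p/2.\tag{19}$$
The structure labelled $i$ extends over the trace with Chern number $2i\pm p$. The torsion coefficients $t_i$ depend only on $\Delta_J$, and they vanish for $|i|\ge g(J)$.

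By Theorem A, either $K'$ is a Berge knot and $Y'=S^3$, or $K'$ is a Tange knot and $Y'=\pm\Sigma$. Gluing $X$ to the reversed trace of the surgery on $J'$ gives a simply connected negative definite manifold $X'$ with boundary $Y'$. Hence $d(Y')\ge0$ [OS1, §9]. So in the Tange case $Y'=\Sigma$.

If $p\ge2g(J)$, sum (19) over all spin$^c$ structures, for both $J$ and $J'$. This gives $d(Y)=d(Y')$, so alternative 1 or 2 holds. If $p=2g(J)-1$ and $K'$ is a Berge knot, then alternative 3 holds.

It remains to exclude the case where $p=2g(J)-1$ and $Y'=\Sigma$.

The exterior of $J$ is irreducible, so $J$ is fibred by [OS3, N]. Thus $K$ is the binding of a rational open book on $-Z$. By Hedden and Plamenevskaya [HP, Theorem 1.1], the invariant of the supported contact structure is the image in $\widehat{HF}(Z)$ of the lowest knot Floer generator. That image is nonzero. So $-Z$ has a tight contact structure with spin$^c$ structure $\mathfrak s_0$.

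The conjugation symmetry of knot Floer homology exchanges $\mathfrak s$ and $\bar{\mathfrak s}\pm PD[K]$, where the sign depends on the orientation of $K$. It must fix $\mathfrak s_0$, so $c_1(\mathfrak s_0)=\pm PD[K']$. Since $p$ is odd, spin$^c$ structures on $Z$ are determined by $c_1$. Hence $\mathfrak s_0$ extends over the trace of the surgery on $J'$ with Chern number $\pm1$. Its label therefore satisfies $|i|=(p-1)/2\ge g(J')$, and (19) gives
$$4d(Z,\mathfrak s_0)=7+1/p .$$

Let $n=\operatorname{rk}A$, and let $\Lambda$ be the intersection lattice of $X'$ with the sign reversed. It has rank $n+1$. Glue each shortest representative $\xi$ of $\mathfrak s_0$ to the above extension. By (18), we obtain characteristic vectors of $\Lambda$ of norm
$$|\xi|^2+1/p=n-7.$$
By Lemma 7.1, they affinely span a hyperplane that misses the origin. So they span $\Lambda\otimes\mathbb R$.

By a theorem of Frøyshov (see [Sc, Theorem 1.3]), the lattice of a simply connected negative definite manifold bounded by $\Sigma$ is diagonal, or is the sum of $E_8$ and a diagonal lattice. The lattice $\mathbb Z^{n+1}$ has no characteristic vector of norm $n-7$. In $E_8\oplus\mathbb Z^{n-7}$, all such vectors lie in $\mathbb Z^{n-7}$, so they do not span. This contradiction proves Theorem B. ∎

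### 7.3. Proof of Corollary C

Let $K\subset L(p,q)$ be a one-bridge knot with an L-space homology sphere surgery. By [R, Proposition 4.5], its knot Floer homology has rank $p$ or $p+2$. Hedden [He, §3] showed that a one-bridge knot of rank $p$ is simple, and that one of rank $p+2$ is $T_L$ or $T_R$.

In the first case, Theorem A shows that $K$ is a Berge or Tange knot. In the second case, Baker [Ba] showed that an L-space homology sphere surgery on $K$ is the Poincaré sphere. This proves the first assertion.

Surgery on a doubly primitive knot along its surface slope gives a lens space or $S^1\times S^2$, and the dual knot is one-bridge [Be]. For a knot in $\Sigma$ the result is not $S^1\times S^2$, because $\Sigma$ bounds no homology ball. The second assertion follows. ∎
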